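# Hypocoercivity of Langevin dynamics with rough potentials and measurable multiplicative noise: the critical Hölder exponent is 4/7

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bertram and Grothaus proved exponential $L^2$ convergence for Langevin dynamics with multiplicative noise, assuming bounds on the Hessian of the potential and on the derivatives of the diffusion matrix. We prove it for every bounded, measurable, uniformly elliptic diffusion matrix $\Sigma(x,v)$. The potential may be singular, and may contain an arbitrarily large term controlled only in $C^\alpha$ with $\alpha>4/7$. This range is optimal in every dimension $d\ge2$: a smooth perturbation of $|x|^2/2$, arbitrarily small in $C^{4/7}$, can destroy exponential convergence. The same example disproves the Helffer–Nier conjecture for general smooth potentials.

## 1. Introduction

### Setting

The following assumptions are in force throughout.

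* The potential $\Phi:\mathbb R^d\to(-\infty,\infty]$ is continuous, is locally Lipschitz on $\Omega=\{\Phi<\infty\}$, and satisfies $0<\int e^{-\Phi}dx<\infty$.
* The matrix field $\Sigma$ on $E=\Omega\times\mathbb R^d$ is measurable, real and symmetric, with $aI\le\Sigma(x,v)\le bI$ for some $0<a\le b<\infty$.

Let $m$ be the probability measure proportional to $e^{-\Phi}dx$, let $\nu$ be the standard Gaussian measure, and put $\mu=m\otimes\nu$. Define
$$T_V=v\cdot\nabla_x-\nabla V\cdot\nabla_v,\qquad T=T_\Phi,\qquad L=T-\nabla_v^*\Sigma\nabla_v,$$
where $\nabla_v^*F=-\operatorname{div}_vF+v\cdot F$. For locally Lipschitz $\Sigma$, this is the Kolmogorov operator of
$$dX=V\,dt,\qquad dV=(\operatorname{div}_v\Sigma-\Sigma V-\nabla\Phi)\,dt+\sqrt{2\Sigma}\,dB .$$
The Poincaré inequality is
$$\Lambda\operatorname{Var}_m(g)\le\int|\nabla g|^2dm\qquad\text{for all }g\in C_c^\infty(\Omega),\tag{P}$$
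with $\Lambda>0$. We write $[W]_\alpha$ for the Hölder seminorm and $\|W\|_{C^\alpha}=\|W\|_\infty+[W]_\alpha$.

### Previous results

Building on [V, DMS], Bertram and Grothaus [BG1, Theorem 1.1] proved exponential convergence in $L^2(\mu)$ under (P) and the following conditions:

* $\Phi\in C^2(\mathbb R^d)$ is bounded below, and $|\nabla^2\Phi|\le C(1+|\nabla\Phi|)$;
* $\Sigma=\Sigma(v)$ is locally Lipschitz, and $|\nabla\Sigma|\le C(1+|v|)^\beta$ for some $\beta<1$;
* if $\beta>-1$, then $|\nabla\Phi|\le C(1+|x|^\gamma)$ for some $\gamma<2/(1+\beta)$.

Their rate depends on $\nabla\Sigma$. The last condition was relaxed in [BG2].

Camrud, Herzog, Stoltz and Gordina [CHSG] treated constant $\Sigma$ and singular potentials satisfying $|\nabla^2\Phi|\le\varepsilon|\nabla\Phi|^2+C_\varepsilon$ for every $\varepsilon>0$. Chen, Grothaus and Pfohl [CGP] recently obtained exponential convergence under this condition for globally Lipschitz $\Sigma(v)$, with essential m-dissipativity as a hypothesis.

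For constant $\Sigma$, explicit rates are given in [CLW, BS, FLL]; the last paper assumes $\nabla^2\Phi\ge-K$. On bounded position spaces, the method of [AAMN] needs only a bounded force.

All these whole-space results assume a pointwise bound on the Hessian. By contrast, (P) is stable under bounded perturbations of $\Phi$. We determine exactly which Hölder classes of perturbations preserve hypocoercivity.

### New results

Let $\mathcal V=\{f\in L^2(\mu):\nabla_vf\in L^2(\mu)\}$ and $D(L)=\{f\in\mathcal V:Lf\in L^2(\mu)\}$, with derivatives taken in distributions on $E$.

**Theorem 1.** The operator $(L,D(L))$ is m-dissipative. If $\Sigma$ is locally Lipschitz, then $C_c^\infty(E)$ is a core.

**Theorem 2.** Let $4/7<\alpha\le1$; if $d=1$, any $\alpha\in[0,1]$ is allowed. Assume (P), and assume $\Phi=U+W$, where $U\in C^2(\Omega)$, $W:\mathbb R^d\to\mathbb R$ is locally Lipschitz, and
$$|\nabla^2U|_{\rm op}\le K+\frac{|\nabla U|^2}{8d+16},\qquad |W(x)-W(y)|\le M|x-y|^\alpha\quad\text{for }|x-y|\le1 .$$
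Then there is $c=c(d,\alpha,K,M,\Lambda)>0$ such that, for all $\theta_1>1$, $t\ge0$ and $f\in L^2(\mu)$,
$$\|e^{tL}f-\mu(f)\|_{L^2(\mu)}\le\theta_1e^{-\theta_2t}\|f-\mu(f)\|_{L^2(\mu)},\qquad \theta_2=c\,\frac{\theta_1-1}{\theta_1}\,\frac{a}{1+ab}.$$

The Lipschitz continuity of $W$ is only a qualitative assumption. No derivative of $W$ or of $\Sigma$ enters the rate.

**Theorem 3.** Let $d\ge2$ and $\varepsilon_0>0$. There is $W\in C^\infty(\mathbb R^d)$ with $\|W\|_{C^{4/7}}\le\varepsilon_0$ such that, for $\Phi=|x|^2/2+W$ and every $\Sigma$ as above,
$$\|e^{tL}-\mu\|_{L^2(\mu)\to L^2(\mu)}=1\qquad\text{for all }t\ge0,$$
and $(1-L)^{-1}$ is not compact.

Thus Theorem 2 fails for every $\alpha\le4/7$ when $d\ge2$. In particular, (P) alone does not imply hypocoercivity.

Helffer and Nier [HN, Conjecture 1.2] conjectured that the Fokker–Planck operator $T_\Phi-\Delta_v+|v|^2/4-d/2$ has compact resolvent if and only if the Witten Laplacian $-\Delta+|\nabla\Phi|^2/4-\Delta\Phi/2$ does. See [Li] for positive results.

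**Corollary 4.** For general smooth potentials, this conjecture is false in every dimension $d\ge2$.

*Proof.* Take $\Phi$ from Theorem 3 and $\Sigma=I$. By Theorem 1, the Fokker–Planck operator is unitarily equivalent to $-L$: conjugate by the square root of the density of $\mu$ and reverse $v$. So its resolvent is not compact. The Witten Laplacian has compact resolvent exactly when $H^1(m)\subset L^2(m)$ is compact. This holds because $m$ is comparable to the Gaussian measure. ∎

Already for $W=0$, Theorems 1 and 2 contain [BG1, Theorem 1.1]. They also contain the Langevin case of the convergence theorem in [CGP], whose m-dissipativity hypothesis is now proved. A new example is
$$\Phi(x)=\tfrac12|x|^2+e^{-3\langle x\rangle}\sin\big(e^{5\langle x\rangle}\big),\qquad\langle x\rangle=(1+|x|^2)^{1/2},$$
with $\alpha=3/5$. It violates every Hessian condition in the results cited above, and its force takes exponentially large values in both radial directions.

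We do not compute $c$. In particular, we do not improve the dimension-free constants known for semiconvex potentials. We also do not treat the non-Gaussian velocity distributions of [BG2, BS, CGP].

### Method

We use the kinetic spaces and the Poincaré-inequality strategy of [AAMN], and a covering at scale $1/|\nabla U|$ in the spirit of [DHHM]. There are two new ingredients.

The first is Proposition 6, a self-improving velocity averaging estimate. It combines averaging ideas from [GLPS, Bo] with a Bony-type frequency decomposition. The second is the construction in Section 5, suggested by the physical phenomenon of particle channeling in bent crystals.

## 2. The generator: proof of Theorem 1

In this section, unmarked norms and pairings are those of $L^2(\mu)$. We use the standard Gaussian inequalities
$$\Big\|f-\int f\,d\nu\Big\|\le\|\nabla_vf\|,\qquad\||v|f\|\le C_d\|f\|_{\mathcal V}.\tag{1}$$
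Let $\mathcal V\subset L^2(\mu)\subset\mathcal V'$ be the usual triple, and give $\mathcal K=\{f\in\mathcal V:Tf\in\mathcal V'\}$ its graph norm. Put
$$H=\Phi+|v|^2/2,\qquad\mathcal E(f)=\int\Sigma\nabla_vf\cdot\nabla_v\bar f\,d\mu,\qquad L^\dagger=-T-\nabla_v^*\Sigma\nabla_v.$$

Fix a smooth $\eta:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The functions $\eta_{jk}=\eta(|x|/j)\eta(H/k)$ are Lipschitz with compact support in $E$. Since $TH=0$,
$$|T\eta_{jk}|\le C|v|/j,\qquad|\nabla_v\eta_{jk}|\le C|v|/k.\tag{2}$$

**$C_c^\infty(E)$ is dense in $\mathcal K$.** By (1) and (2), multiplication by $\eta_{jj}$ is uniformly bounded on $\mathcal V$ and converges strongly to the identity. By duality and density, the same holds on $\mathcal V'$. Also $fT\eta_{jj}\to0$ in $L^2(\mu)$ for $f\in\mathcal V$. Hence compactly supported functions are dense in $\mathcal K$.

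For such a function, $\nabla\Phi\cdot\nabla_vf\in L^2$, so $v\cdot\nabla_xf\in L^2_xH^{-1}_v$. Mollification in $x$ commutes with $v\cdot\nabla_x$, and therefore converges in $\mathcal K$. It produces compactly supported $H^1$ functions, which can be approximated by test functions.

**Maximality.** By density, $T$ is skew-symmetric on $\mathcal K$. Therefore
$$\min(1,a)\|f\|_{\mathcal V}\le\|(1-L)f\|_{\mathcal V'}\qquad(f\in\mathcal K),\tag{3}$$
and likewise for $L^\dagger$. Given $\ell\in\mathcal V'$, the estimate for $L^\dagger$ on test functions and the Hahn–Banach theorem give $f\in\mathcal V$ with $(1-L)f=\ell$. This equation implies $f\in\mathcal K$.

Thus $1-L$, and similarly $1-L^\dagger$, maps $\mathcal K$ bijectively onto $\mathcal V'$. Since $D(L)\subset\mathcal K$ and $\operatorname{Re}\langle Lf,f\rangle=-\mathcal E(f)$, the operator $L$ is m-dissipative.

**The core.** Let $\Sigma$ be locally Lipschitz. Denote mollification in $(x,v)$ by a subscript $\epsilon$. Friedrichs' lemma states that
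$$\partial(cw_\epsilon)-(\partial(cw))_\epsilon\to0\quad\text{in }L^2$$
for locally Lipschitz $c$, compactly supported $w\in L^2$, and any first-order partial derivative $\partial$. Apply it to $\partial_{x_i}(v_if)$ and to $\partial_{v_i}(\Sigma_{ij}\partial_{v_j}f)$. It shows that each compactly supported $f\in D(L)$ is a graph-norm limit of test functions.

Now let a real $g\in L^2(\mu)$ be orthogonal to $(1-L)C_c^\infty(E)$. For real $\phi\in C_c^\infty(E)$ and $f\in D(L)$, we get $\langle g,(1-L)(\phi f)\rangle=0$, that is,
$$\langle\phi g,(1-L)f\rangle=\langle g,\ fL\phi+2\Sigma\nabla_v\phi\cdot\nabla_vf\rangle .$$
As a functional of $f$, the right side defines some $\ell\in\mathcal V'$. Since $(1-L)D(L)=L^2(\mu)$, it follows that $\phi g=(1-L^\dagger)^{-1}\ell\in\mathcal K$.

We may therefore test $(1-L^\dagger)g=0$ with $\eta_{jk}^2g$:
$$\|\eta_{jk}g\|^2+\mathcal E(\eta_{jk}g)=\int g^2\big(\Sigma\nabla_v\eta_{jk}\cdot\nabla_v\eta_{jk}+\eta_{jk}T\eta_{jk}\big)d\mu .$$
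On the support of $\eta_{jk}$ we have $|v|^2\le4k+C_j$. By (1) and (2), the right side is at most
$$Cb(4k+C_j)k^{-2}\|g\|^2+Cj^{-1}\|g\|\,\|\eta_{jk}g\|_{\mathcal V}.$$
Absorb the last factor by Young's inequality. Letting $k\to\infty$ and then $j\to\infty$ gives $g=0$. ∎

## 3. Velocity averaging with a rough force

Write $\|u\|_s$ for the norm of $L^2(\mathbb R^d_x;H^s(\mathbb R^d_v))$, with Lebesgue measure.

**Lemma 5.** Let $0<s<1/2$, $|e|=1$ and $c\in\mathbb R$. Suppose $u\in H^1(\mathbb R^d_v)$ has compact support and $(e\cdot v-c)u=G_0+G_1+G_2$. Then, for $R\ge1$,
$$R^{1+s}\|u\|_{H^{-s}}\le C_s\big(\|u\|_{H^1}+R^2\|G_0\|_{L^2}+R^3\|G_1\|_{H^{-1}}+R^{3+s}\|G_2\|_{H^{-1-s}}\big).$$

*Proof.* After a rotation and a translation, $v_1u=G:=G_0+G_1+G_2$. Let $w=(w_1,w')$ be the Fourier variable, so that $|\partial_{w_1}\hat u|=|\hat G|$.

The region $|w|>R$ contributes at most $R^{-1-s}\|u\|_{H^1}$ to $\|u\|_{H^{-s}}$. For $|w|\le R$, the fundamental theorem of calculus gives
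$$|\hat u(w)|^2\le\frac2R\int_R^{2R}|\hat u(t,w')|^2dt+6R\int_{-R}^{2R}|\hat G(t,w')|^2dt .$$
Multiply by $|w_1|^{-2s}$ and integrate over $|w|\le R$. Since $s<1/2$, the result is at most
$$C_s\Big(R^{-2-2s}\|u\|_{H^1}^2+R^{2-2s}\int_{|w|\le3R}|\hat G|^2\Big).$$
Finally, $\|\hat G_i\|_{L^2(|w|\le3R)}\le(4R)^\sigma\|G_i\|_{H^{-\sigma}}$ for every $\sigma\ge0$. ∎

**Proposition 6.** Let $4/7<\beta\le2/3$. There are $\kappa_0,C>0$, depending only on $d$ and $\beta$, with the following property. Let $W$ be Lipschitz with $\kappa:=\|W\|_{C^\beta}\le\kappa_0$. Let $u\in H^1(\mathbb R^{2d})$ have compact support, and let $\tau\in\mathbb R$. Then
$$\|\nabla W\cdot\nabla_vu\|_{H^{-1}_xH^{-2}_v}\le C\kappa\,\mathcal N,\qquad\text{where }\ \mathcal N=\|u\|_1+\|(T_W-i\tau)u\|_{-1}.$$

*Proof.* Because $\beta>4/7$, we can choose $s\in(0,1/2)$ with
$$\beta(3+s)>2.\tag{4}$$
Let $\xi$ be the Fourier variable of $x$. Let $\Pi_0$ project onto $|\xi|<1$, and let $\Pi_k$ project onto $2^{k-1}\le|\xi|<2^k$ for $k\ge1$. Put
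$$R_k=2^{\beta k/2},\qquad A=\sup_{k\ge0}R_k^{1+s}\|\Pi_ku\|_{-s}.$$
Then $A<\infty$, since $u\in H^1$.

Take a smooth Littlewood–Paley decomposition $W=\sum_{j\ge0}W_j$, with $\hat W_j$ supported in $2^{j-1}\le|\xi|\le2^{j+1}$ for $j\ge1$. We have $\|\nabla W_j\|_\infty\le C\kappa2^{(1-\beta)j}$, and $\sum\nabla W_j$ converges boundedly almost everywhere to $\nabla W$. Split
$$\Pi_k(\nabla W\cdot\nabla_vu)=F_k+F_k'$$
into the terms with $j\le k+2$ and those with $j\ge k+3$. Then
$$\|F_k\|_0\le C\kappa2^{(1-\beta)k}\mathcal N.\tag{5}$$
In the $j$-th term of $F_k'$, only the pieces $\Pi_lu$ with $|l-j|\le2$ contribute. Hence
$$\|F_k'\|_{-1-s}\le C\kappa A\sum_{j>k}2^{(1-\beta)j}R_j^{-1-s}\le C\kappa A\,2^{(1-\beta)k}R_k^{-1-s}.\tag{6}$$
The series converges precisely because of (4).

Set $g=(T_W-i\tau)u$. On the $k$-th frequency shell,
$$i(\xi\cdot v-\tau)\hat u=\hat F_k+\hat g+\hat F_k'.$$
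For $k\ge1$, divide by $i|\xi|$, apply Lemma 5 with $R=R_k$, and take the $L^2$ norm in $\xi$:
$$R_k^{1+s}\|\Pi_ku\|_{-s}\le C\mathcal N+C2^{-k}\big(R_k^2\|F_k\|_0+R_k^3\mathcal N+R_k^{3+s}\|F_k'\|_{-1-s}\big).$$
Now $R_k^2=2^{\beta k}$ and $R_k^3\le2^k$. By (5) and (6), the right side is at most $C(1+\kappa)\mathcal N+C\kappa A$. The term $k=0$ in the definition of $A$ is at most $\mathcal N$.

For small $\kappa_0$ we conclude that $A\le C\mathcal N$. Then (5) and (6) give
$$2^{-k}\|\Pi_k(\nabla W\cdot\nabla_vu)\|_{-2}\le C\kappa2^{-\beta k}\mathcal N.$$
Sum over $k$. ∎

We next use Nečas' inequality [BF, Chapter IV]. On a bounded connected Lipschitz domain $Q$, every $g\in L^2(Q)$ satisfies
$$\inf_c\|g-c\|_{L^2(Q)}\le C_Q\|\nabla g\|_{H^{-1}(Q)}.$$
Below, $B_r$ is the ball of radius $r$ about $0$, and $H^{-1}(\nu)$ is the dual of $H^1(\nu)$.

**Proposition 7.** Let $\alpha$ be as in Theorem 2, and let $V$ be Lipschitz on $B_2$ with $[V]_\alpha\le M$. For $f\in C_c^\infty(\mathbb R^{2d})$ and $\tau\in\mathbb R$, put $\rho=\int f\,d\nu$ and
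$$\mathcal D=\|\nabla_vf\|_{L^2(B_2;L^2(\nu))}+\|(T_V-i\tau)f\|_{L^2(B_2;H^{-1}(\nu))}.$$
Then, for every $\varepsilon>0$,
$$\inf_{c\in\mathbb C}\|\rho-c\|_{L^2(B_1)}\le\varepsilon\|f\|_{L^2(B_2;L^2(\nu))}+C(d,\alpha,M,\varepsilon)\,\mathcal D .$$

*Proof.* Abbreviate the norm of $f$ on the right by $\|f\|$. For $(t,x)\in Q=(0,1)\times B_1$, set $\tilde f=e^{-i\tau t}f$ and $\tilde\rho=e^{-i\tau t}\rho$. Then
$$\inf_c\|\rho-c\|_{L^2(B_1)}\le\inf_c\|\tilde\rho-c\|_{L^2(Q)},$$
so it suffices to bound the right side.

*The case $\alpha>4/7$.* Fix $4/7<\beta<\min(\alpha,2/3)$. Subtract $V(0)$ from $V$, cut off, and mollify at scale $\ell$. Up to a constant, this gives $V=V_\ell+W$ on $B_{3/2}$, where $W$ is Lipschitz on $\mathbb R^d$ and
$$|\nabla V_\ell|\le C_\ell,\qquad\kappa:=\|W\|_{C^\beta}\le CM\ell^{\alpha-\beta}.$$
Take $\ell$ so small that $\kappa\le\min(\kappa_0,1/2)$. Choose $\zeta\in C_c^\infty(B_{3/2})$ equal to $1$ on $B_1$, and put
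$$u=\zeta(x)\,\eta(|v|^2/2+W)\,f.$$
Then $u=f$ on $B_1\times B_1$, and $u=0$ for $|v|\ge3$. The energy cutoff is annihilated by $T_W$, so
$$(T_W-i\tau)u=\zeta\eta\,\big[(T_V-i\tau)f+\nabla V_\ell\cdot\nabla_vf\big]+\eta f\,v\cdot\nabla\zeta .$$
Consequently $\mathcal N\le C\|f\|+C_\ell\mathcal D$, with $C$ independent of $\ell$.

On $B_1\times B_1$ we have
$$h:=(v\cdot\nabla_x-i\tau)f=(T_V-i\tau)f+\nabla V_\ell\cdot\nabla_vf+\nabla W\cdot\nabla_vu.$$
Choose $\psi_0,\dots,\psi_d\in C_c^\infty(B_1)$ with $\int\psi_jv_k\,dv=\delta_{jk}$, where $v_0:=1$. Proposition 6 gives
$$\Big\|\int h\psi_j\,dv\Big\|_{H^{-1}(B_1)}\le C\kappa\|f\|+C_\ell\mathcal D.$$
Now integrate the identity
$$(\partial_t+v\cdot\nabla_x)\tilde\rho=e^{-i\tau t}h-(\partial_t+v\cdot\nabla_x)(\tilde f-\tilde\rho)$$
against each $\psi_j$. Since $\|f-\rho\|\le\mathcal D$ by the Gaussian Poincaré inequality,
$$\|\nabla_{t,x}\tilde\rho\|_{H^{-1}(Q)}\le C\kappa\|f\|+C_\ell\mathcal D.$$
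Apply Nečas' inequality and choose $\ell$ small.

*The case $d=1$.* We may assume $|V|\le2M$. Take a nonnegative $\vartheta\in C_c^\infty((2M+1,2M+2))$ with integral $1$, and put
$$\psi_\pm=1_{\{\pm v>0\}}\vartheta(v^2/2+V).$$
These functions are smooth in $v$, and satisfy $T_V\psi_\pm=0$ and $\int v\psi_\pm dv=\pm1$. The function $k(x)=\int\psi_\pm dv$ is bounded above and below by positive constants depending only on $M$.

Integrating $(\partial_t+T_V)\tilde f=e^{-i\tau t}(T_V-i\tau)f$ against $\psi_\pm\,dv$ gives
$$k\,\partial_t\tilde\rho\pm\partial_x\tilde\rho=\partial_tr_0^\pm+\partial_xr_1^\pm+r_2^\pm,\qquad\|r_j^\pm\|_{L^2(Q)}\le C\mathcal D.$$
Divide by $k$ and change variables by $dy=k\,dx$. Then $(\partial_t\pm\partial_y)\tilde\rho$ have $H^{-1}$ norm at most $C\mathcal D$, on a rectangle with sides comparable to $1$. Nečas' inequality finishes the proof. ∎

## 4. Proof of Theorem 2

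Constants in this section depend only on $d,\alpha,K,M,\Lambda$.

**Step 1: the local scale.** Let $W_1$ be a mollification of $W$ at scale $1$. Then $|W-W_1|+|\nabla W_1|+|\nabla^2W_1|\le CM$. Replace $(U,W)$ by $(U+W_1,W-W_1)$ and enlarge $K$ and $M$. We may then assume
$$|W|\le M,\qquad|\nabla^2U|_{\rm op}\le K+\theta|\nabla U|^2,\qquad\theta=\frac1{4d+8}\le\frac1{12}.$$
The probability measure $m_0\propto e^{-U}dx$ is comparable to $m$, so it also satisfies a Poincaré inequality.

Choose $A\ge1$ with $\theta A^2\ge K$, and put $r=(A^2+|\nabla U|^2)^{-1/2}$. Then
$$r\le1,\qquad|\nabla U|\le r^{-1},\qquad|\nabla^2U|_{\rm op}\le\theta r^{-2},\qquad|\nabla r|\le\theta .$$
On a segment in $\Omega$ starting at $x$ and of length at most $4r(x)$, we have $\frac23r(x)\le r\le\frac43r(x)$. Hence $\Phi$ stays bounded there, and the segment cannot reach $\partial\Omega$. So $B(x,4r(x))\subset\Omega$, and these bounds on $r$ hold in that ball.

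**Step 2: a weighted Poincaré inequality.** We claim that
$$\operatorname{Var}_m(g)\le C\int r^2|\nabla g|^2dm\qquad(g\in C_c^\infty(\Omega)).\tag{7}$$
It suffices to treat real $g$ and the measure $m_0$. Norms in this step are those of $L^2(m_0)$.

The vector field $Z=r^2\nabla U$ satisfies
$$|Z|\le r,\qquad|\operatorname{div}Z|\le(d+2)\theta=\tfrac14,\qquad Z\cdot\nabla U=1-A^2r^2.$$
Thus $Z\cdot\nabla U-\operatorname{div}Z\ge\frac12-1_S$, where $S=\{r\ge1/(2A)\}$. Multiplying by $h^2$ and integrating by parts gives
$$\|h\|\le4\|r\nabla h\|+2\|h1_S\|\tag{8}$$
for compactly supported Lipschitz $h$. The cutoffs $\chi_j=\eta(|x|/j)\eta(U/j)$ satisfy $|\nabla\chi_j|\le C/(jr)$. Hence (8) extends to the class $\mathcal B$ of bounded locally Lipschitz functions with bounded gradient.

For $g\in\mathcal B$ and $0<\delta\le1$, take $h=g\max(r,\delta)^{-2}$. Then $|r\nabla h|\le\delta^{-2}|r\nabla g|+2\theta|h|$. Since $8\theta\le2/3$, (8) yields
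$$\|g\max(r,\delta)^{-2}\|\le12\delta^{-2}\|r\nabla g\|+24A^2\|g\|.\tag{9}$$
Taking $g=1$ and $\delta\to0$ shows that $r^{-2}\in L^2(m_0)$. Thus $\|\nabla\chi_j\|\to0$, and the Poincaré inequality also extends to $\mathcal B$.

Let $g\in\mathcal B$ have mean zero, and put $\psi=\min(1,r/\delta)$. By the Poincaré inequality for $g\psi$, followed by (9),
$$\begin{aligned}\|g\|&\le\|g(1-\psi)\|+C\|\nabla(g\psi)\|\\&\le C\delta^{-1}\big(\|r\nabla g\|+\|g1_{\{r\le\delta\}}\|\big)\le C\delta^{-1}\|r\nabla g\|+C\delta\|g\|.\end{aligned}$$
A small choice of $\delta$ proves (7).

**Step 3: a kinetic Poincaré inequality.** We show that, for $f\in\mathcal K$ with $\mu(f)=0$ and all $\tau\in\mathbb R$,
$$\|f\|_{L^2(\mu)}^2\le C\big(\|\nabla_vf\|_{L^2(\mu)}^2+\|(T-i\tau)f\|_{\mathcal V'}^2\big).\tag{10}$$

Choose a maximal disjoint family of balls $B(x_j,r_j/10)$, where $r_j=r(x_j)$. By Step 1, the balls $B(x_j,r_j/2)$ cover $\Omega$. By volume comparison, the balls $B(x_j,2r_j)$ are locally finite and have overlap bounded in terms of $d$. So there is a smooth partition of unity $(\phi_j)$, with $\phi_j$ supported in $B^j=B(x_j,r_j)$ and $|\nabla\phi_j|\le C/r$.

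First let $f\in C_c^\infty(E)$, with arbitrary mean, and put $\rho=\int f\,d\nu$. Let $c_j$ be the Lebesgue mean of $\rho$ on $B^j$, and set $g=\sum c_j\phi_j$. Since $\sum\nabla\phi_j=0$,
$$|\rho-g|+r|\nabla g|\le C\sum_j1_{B^j}|\rho-c_j|.$$
Therefore (7) gives
$$\operatorname{Var}_m(\rho)\le C\sum_j\int_{B^j}|\rho-c_j|^2dm .$$

Rescale by $x=x_j+r_jy$. The potentials $V(y)=\Phi(x_j+r_jy)$ have uniformly bounded $C^\alpha$ seminorms on $B_2$. In particular, the density of $m$ varies there by a bounded factor. Moreover $T_V-i\tau r_j=r_j(T-i\tau)$, and $r_j\le1$. Apply Proposition 7 on each ball and sum:
$$\operatorname{Var}_m(\rho)\le C\varepsilon^2\|f\|_{L^2(\mu)}^2+C_\varepsilon\big(\|\nabla_vf\|_{L^2(\mu)}^2+\|(T-i\tau)f\|_{\mathcal V'}^2\big).$$
By density this holds for all $f\in\mathcal K$. If $\mu(f)=0$, then (1) gives $\|f\|_{L^2(\mu)}^2\le\operatorname{Var}_m(\rho)+\|\nabla_vf\|_{L^2(\mu)}^2$. A small choice of $\varepsilon$ proves (10).

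**Step 4: decay.** Norms are now those of $L^2(\mu)$. Since $L1=L^\dagger1=0$, the semigroup fixes constants, and $L$ restricts to an m-dissipative operator on the mean-zero subspace.

For mean-zero $f\in D(L)$, put $h=(L-i\tau)f$. Then
$$a\|\nabla_vf\|^2\le\mathcal E(f)\le\|h\|\|f\|,\qquad\|(T-i\tau)f\|_{\mathcal V'}\le\|h\|+\sqrt{b\,\mathcal E(f)}.$$
By (10), $\|f\|^2\le C(a^{-1}+b)\|h\|\|f\|+C\|h\|^2$. Since $a^{-1}+b\ge2$, this gives
$$\|(L-i\tau)f\|\ge\kappa\|f\|,\qquad\kappa=\frac{c'a}{1+ab}.$$

Wei's theorem [We, Theorem 1.3] states that an m-dissipative operator on a Hilbert space which satisfies such a bound for all real $\tau$ generates a semigroup of norm at most $e^{\pi/2-\kappa t}$. The norm is also at most $1$. It is therefore at most $e^{\vartheta(\pi/2-\kappa t)}$ for every $\vartheta\in[0,1]$. Take $\vartheta=\frac2\pi(1-1/\theta_1)$ and use $e^{1-1/\theta_1}\le\theta_1$. ∎

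## 5. Failure at the exponent 4/7

We work in dimension $2$ with real functions. Let $v^\perp=(-v_2,v_1)$, and let $\partial_\varphi=v^\perp\cdot\nabla_v$ be the angular derivative. Fix an open disc $B$ and an integer $N\ge2$, and put
$$\mathcal O=B\times\{1/N<|v|<N\}.$$
We use the Lebesgue norms $\|\cdot\|_s$ of Section 3.

The idea is to cut circular grooves into the potential, of depth $\lambda^2$, width $\lambda^{7/2}$ and radius of order $\lambda^{3/2}$. Particles moving almost tangentially are trapped in a groove and turned. This lets us cancel part of an angular derivative $\partial_\varphi G$ at finite cost. Repeating the construction at many scales cancels it at arbitrarily small cost.

### 5.1 One scale

**Proposition 8.** There are an absolute constant $C_0$ and a constant $C_1=C_1(N)$ with the following property. Given $V\in C^\infty(\mathbb R^2)$, $f,G\in C_c^\infty(\mathcal O)$, $t\in[0,1]$ and $\delta>0$, there are $W\in C_c^\infty(B)$ and $f',G'\in C_c^\infty(\mathcal O)$ such that
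$$[W]_{4/7}\le C_0,\qquad\|W\|_\infty\le\delta,\qquad\|f'-f\|_0\le\delta,\tag{11}$$
$$\|(T_{V+W}f'-\partial_\varphi G')-(T_Vf-\partial_\varphi G)\|_{-1}\le\delta,\tag{12}$$
$$\begin{aligned}\|\nabla_vf'\|_0^2&\le\|\nabla_vf\|_0^2+C_1t^2\|G\|_0^2+\delta,\\ \|G'\|_0^2&\le(1-t)^2\|G\|_0^2+C_1\|\nabla_vf\|_0^2+\delta.\end{aligned}\tag{13}$$

*Proof.* We will choose a number $\sigma$, then a function $\xi$, and finally a large integer $n$. Constants $C$ depend only on $N$. Constants implicit in $O(\cdot)$ may depend on everything except $n$.

**Step 0: geometry.** Put
$$\lambda=n^{-1/2},\qquad R=\lambda^{3/2},\qquad s_0=10N^2.$$
Let $\mathbb T$ be the torus $[-2s_0,2s_0)^2$ with normalized measure, and let $z\in\mathbb T$ be the class of $x/R$. Set
$$s=|z|,\quad e=z/s,\quad y=ns,\quad p=v\cdot e,\quad q=v\cdot e^\perp,\quad P=p/\lambda.$$
These coordinates are used only where $s_0-1<s<s_0+2$.

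Fix a smooth $1$-periodic function $w$ that vanishes near the integers and satisfies $|w|\le1$ and $w'(y)=y-\frac12$ on $[\frac14,\frac34]$. Put $w_n=w\,1_{[ns_0,\,n(s_0+1)]}$. Define
$$W=\lambda^2w_n(y)$$
on the period cells contained in $B$, and $W=0$ elsewhere. For large $n$, these cells cover a neighbourhood of the spatial supports of all functions used below.

On these cells $\nabla W=R^{-1}w_n'(y)e$. Hence
$$[W]_{4/7}\le(2\lambda^2)^{3/7}\big(\|w'\|_\infty\lambda^{-3/2}\big)^{4/7}=:C_0,$$
which is an absolute constant. Direct differentiation gives
$$\begin{gathered}T_Ws=\frac pR,\qquad T_Wy=\frac P{\lambda R},\qquad T_We^\perp=-\frac{q\,e}{Rs},\\ T_Wp=\frac{q^2/s-w_n'}R,\qquad T_Wq=-\frac{pq}{Rs}.\end{gathered}\tag{14}$$

Let $\omega=1_{\{s_0-1<s<s_0+2\}}(1+|P|)^{-1}$. We use three facts as $n\to\infty$.

**(a)** A function supported in $\mathcal O$ and of size $O(\lambda^{-1/2}\omega)$ tends to zero in $L^1$ and in $\|\cdot\|_{-1}$. Indeed, $\int_{-N}^N\lambda^{-1/2}\omega\,dp=O(\lambda^{1/2}\log\lambda^{-1})$, and $H^1(\mathbb R^2)\subset L^\infty_pL^2_q$.

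**(b)** For $h\in C_c(\mathcal O)$, we have $\limsup\|\lambda^{-1/2}\omega h\|_0\le C\|h\|_0$. To see this, replace $h^2$ by its supremum in $x$ on each cell, and use
$$\int_{S^1}\lambda^{-1}(1+|v\cdot e|/\lambda)^{-2}\,de\le C\qquad(|v|\ge1/N).$$

**(c)** For $h\in C_c(\mathcal O\times\mathbb T)$, we have $\|h(x,v,x/R)\|_0\to\|h\|_{L^2(\mathcal O\times\mathbb T)}$, by Riemann sums.

**Step 1: adapting $f$ to the grooves.** Fix a smooth function $\Gamma$ with $\Gamma(u)=0$ for $u\le3$ and $\Gamma(u)=\sqrt u$ for $u\ge4$. For $|u|\le1$, define
$$\Psi(u,P)=\operatorname{sgn}(P)\,\Gamma(P^2+2u)-P.$$
This function is smooth, and
$$|\Psi|+|\Psi_P|\le\frac C{1+|P|},\qquad P\Psi_u=1+\Psi_P.$$
From now on, evaluate $\Psi$ at $(w_n(y),P)$. By (14),
$$T_W(\lambda\Psi)=R^{-1}\big(w_n'+\Psi_P\,q^2/s\big).\tag{15}$$

Let $\xi\in C_c^\infty(\mathcal O\times\mathbb T)$ be independent of $n$; it is chosen in Step 4. Fix $\zeta\in C_c^\infty((s_0-1,s_0+2))$ equal to $1$ on $[s_0,s_0+1]$. Put
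$$F=f-R\,\xi(x,v,z),\qquad k=\zeta(s)\,e\cdot\nabla_vF,$$
$$f_1=F+\lambda\Psi k,\qquad G_1=-\lambda^{-1/2}\Psi\,qk/s.$$
We have $|k|+|\nabla_vk|=O(1)$, $T_Wk=O(1/R)$, and
$$T_WF=v\cdot\nabla_xf-v\cdot\nabla_z\xi-R^{-1}w_n'k+O(R).$$
By (15), the terms containing $w_n'k$ cancel in $T_Wf_1$:
$$T_Wf_1=v\cdot\nabla_xf-v\cdot\nabla_z\xi+R^{-1}\Psi_Pq^2k/s+O(R+\lambda^{-1/2}\omega).$$
Since $\partial_\varphi p=-q$, we also have
$$\partial_\varphi G_1=R^{-1}\Psi_Pq^2k/s+O(\lambda^{-1/2}\omega).$$
Finally, $|f_1-f|+|\nabla_v(f_1-f)|=O(R+\omega)$, so $\|f_1-f\|_1\to0$. Using (a), we obtain
$$\|T_{V+W}f_1-T_Vf-\partial_\varphi G_1+v\cdot\nabla_z\xi\|_{-1}\to0.\tag{16}$$
The definition of $G_1$ gives
$$|G_1|\le C\lambda^{-1/2}\omega\,\big(|\nabla_vf|+O(R)\big).\tag{17}$$

**Step 2: trapped particles.** For $s_0<s<s_0+1$ and $|q|<N$, put
$$Y=\{y\}-\tfrac12-q^2/s,\qquad I=P^2+Y^2,$$
where $\{y\}$ is the fractional part. Fix a smooth $A\ge0$ that vanishes on $[1/100,\infty)$ and satisfies $\iint A(P^2+Y^2)\,dP\,dY=1$.

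Since $0\le q^2/s<1/10$, the condition $I\le1/100$ forces $\{y\}\in[0.4,0.7]$. So $A(I)$ is smooth, and $Y=w_n'-q^2/s$ on its support. There, (14) gives
$$T_WP=-\frac Y{\lambda R},\qquad T_WY=\frac P{\lambda R}+\frac{3pq^2}{Rs^2},\qquad T_WI=\frac{6Ypq^2}{Rs^2}=O(\lambda^{-1/2}).$$

Fix $\gamma\in C_c^\infty((s_0,s_0+1))$ such that $\gamma(|z|)$ has mean $\pi$ on $\mathbb T$. Set $J=-tG$ and
$$\chi=\lambda^{1/2}A(I)\,s\gamma(s)\operatorname{sgn}(q)\,J(x,qe^\perp),\qquad S=\gamma(s)\,|q|\,(\partial_\varphi J)(x,qe^\perp).$$
Both functions are smooth, because $J$ vanishes near $v=0$. On the support of $\chi$ we have $|v-qe^\perp|=|p|\le\lambda$. Hence $\chi\in C_c^\infty(\mathcal O)$ for large $n$.

By (14) and the identity $(qe^\perp)^\perp=-qe$,
$$T_W\big[J(x,qe^\perp)\big]=\frac q{Rs}(\partial_\varphi J)(x,qe^\perp)+O(1+|p|/R).$$
Consequently,
$$T_W\chi=\lambda^{-1}A(I)S+O(\omega),\qquad|\nabla_v\chi|\le C\lambda^{-1/2}\omega\,\big(|J(x,v)|+O(\lambda)\big).\tag{18}$$
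Fact (a), applied also to $\nabla V\cdot\nabla_v\chi$, gives
$$\|T_{V+W}\chi-\lambda^{-1}A(I)S\|_{-1}\to0.\tag{19}$$

**Step 3: removing the finest oscillation.** The function $\bar A(y,q,s)=\int A(P^2+Y^2)\,dP$ is smooth and $1$-periodic in $y$, with mean $1$.

Let $2\sigma>0$ be smaller than $1/N$ and than the distance from $\operatorname{supp}G$ to $\partial\mathcal O$. Take a probability density $\phi_\sigma\in C_c^\infty((\sigma,2\sigma))$. For fixed $x$ and $q$, the function
$$\big(\lambda^{-1}A(I)-\phi_\sigma(p)\bar A\big)S$$
has integral zero in $p$. For $\lambda<\sigma$, it is therefore the $p$-derivative of a function bounded by $C|S|$ and supported in $|p|\le2\sigma$. Its $\|\cdot\|_{-1}$ norm is at most $C_G\sqrt\sigma$. Here and below, $C_G$ is independent of $\sigma$, $\xi$ and $n$.

Define
$$\tilde\chi=\frac R{np}\,\phi_\sigma(p)\,S\int_0^y\big(\bar A(y',q,s)-1\big)dy'.$$
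This is $R/n$ times a fixed smooth function of $(x,v,z,y)$, periodic in $y$ and compactly supported in $(x,v)\in\mathcal O$. Thus $\|\tilde\chi\|_1\to0$. We have $T_{V+W}y=np/R$, while $T_{V+W}$ applied to $x$, $v$ or $z$ is $O(1/R)$. Hence
$$T_{V+W}\tilde\chi=\phi_\sigma(p)(\bar A-1)S+O(1/n).$$
Put $h_\sigma=\phi_\sigma(p)S$. This is an element of $C_c^\infty(\mathcal O\times\mathbb T)$ independent of $n$. Together with (19), we obtain
$$\limsup_n\|T_{V+W}(\chi-\tilde\chi)-h_\sigma\|_{-1}\le C_G\sqrt\sigma.\tag{20}$$

**Step 4: averaging over directions.** The mean of $h_\sigma$ over $z\in\mathbb T$ is
$$\bar h_\sigma(x,v)=\frac12\int_{S^1}\phi_\sigma(p)\,|q|\,(\partial_\varphi J)(x,v-pe)\,de.$$
As $e$ traverses the circle, $p$ traverses $[-|v|,|v|]$ twice, and $|dp|=|q|\,de$. Hence $\|\bar h_\sigma-\partial_\varphi J\|_0\le C_G\sigma$. Fix $\sigma$ so that $C_G(\sigma+\sqrt\sigma)<\delta/2$.

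Next choose $\xi\in C_c^\infty(\mathcal O\times\mathbb T)$ with
$$\|v\cdot\nabla_z\xi-(h_\sigma-\bar h_\sigma)\|_{L^2(\mathcal O\times\mathbb T)}<\delta/4.\tag{21}$$
To construct it, truncate the Fourier series of $h_\sigma-\bar h_\sigma$ in $z$. For each remaining frequency $\ell\ne0$, cut off the coefficient in a thin neighbourhood of the null set $\{v\cdot\ell=0\}$, and divide it by $iv\cdot\ell$. Then take the real part of the sum.

**Step 5: conclusion.** Set
$$f'=f_1+\chi-\tilde\chi,\qquad G'=G+J+G_1=(1-t)G+G_1.$$
For large $n$, (11) is clear. Estimate (12) follows from (16), (20), (21) and (c).

By (17), (18) and (b),
$$\limsup\|G_1\|_0\le C\|\nabla_vf\|_0,\qquad\limsup\|\nabla_v\chi\|_0\le Ct\|G\|_0.$$
By (a), both $G_1$ and $\nabla_v\chi$ tend to zero in $L^1$. So their inner products with the fixed bounded functions $G$ and $\nabla_vf$, respectively, tend to zero. Expanding the squares gives (13) for large $n$. ∎

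### 5.2 Many scales

**Proposition 9.** Given $V\in C^\infty(\mathbb R^2)$, $G_0\in C_c^\infty(\mathcal O)$ and $\varepsilon>0$, there are $W\in C_c^\infty(B)$ and $f\in C_c^\infty(\mathcal O)$ with
$$\|W\|_{C^{4/7}}\le\varepsilon,\qquad\|f\|_1+\|T_{V+W}f+\partial_\varphi G_0\|_{-1}\le\varepsilon.$$

*Proof.* We first prove this with the bound on $W$ replaced by $[W]_{4/7}\le2C_0$ and $\|W\|_\infty\le\varepsilon$.

Define $a_0=b_0=1$ and
$$a_{j+1}=a_j+C_1b_j,\qquad\frac1{b_{j+1}}=\frac1{b_j}+\frac1{C_1a_j},\qquad t_j=\frac{b_j}{b_j+C_1a_j}.$$
With $t=t_j$, (13) gives
$$a_j\|\nabla_vf'\|_0^2+b_j\|G'\|_0^2\le a_{j+1}\|\nabla_vf\|_0^2+b_{j+1}\|G\|_0^2+(a_j+b_j)\delta.\tag{22}$$
The ratios $\varrho_j=a_j/b_j\ge1$ satisfy
$$\varrho_{j+1}=\varrho_j+C_1+C_1^{-1}+\varrho_j^{-1}.$$
They grow at most linearly, so $\sum1/\varrho_j=\infty$. Since $b_j/b_{j+1}=1+1/(C_1\varrho_j)$, it follows that $b_j\to0$.

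Fix $l$ with $b_l\|G_0\|_0^2$ as small as desired. Starting from $(f,G)=(0,G_0)$, apply Proposition 8 with $t=t_{l-1},\dots,t_0$, in that order. At each step, add the new perturbation to the potential. Let $W$ be the sum of the perturbations, and let $(f,G)$ be the final pair.

By (22), $\|\nabla_vf\|_0^2+\|G\|_0^2$ is at most $b_l\|G_0\|_0^2$ plus an arbitrarily small error. By (11) and (12), the quantities
$$\|W\|_\infty,\qquad\|f\|_0,\qquad\|T_{V+W}f-\partial_\varphi G+\partial_\varphi G_0\|_{-1}$$
can be made arbitrarily small. Since $\|\partial_\varphi G\|_{-1}\le N\|G\|_0$, this gives the required bound involving $f$.

It remains to control $[W]_{4/7}$. Suppose $W'$ is the sum of the earlier perturbations and $W''$ is the next one, so that $[W'']_{4/7}\le C_0$ and $\|W''\|_\infty\le\delta$. Treating distances below and above $\delta$ separately gives
$$[W'+W'']_{4/7}\le\max\big\{C_0+\|\nabla W'\|_\infty\delta^{3/7},\ [W']_{4/7}+2\delta^{3/7}\big\}.$$
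Choosing the successive values of $\delta$ small enough keeps $[W]_{4/7}\le2C_0$.

Finally, fix $\ell$ with $2C_0\ell^{-4/7}\le\varepsilon/2$. Apply what we have proved to $V(\ell x)$ and $\ell G_0(\ell x,v)$ on the disc $B/\ell$, with a sufficiently small tolerance. Then $W(x/\ell)$ and $f(x/\ell,v)$ have all the required properties. ∎

### 5.3 Proof of Theorem 3

We may assume $\varepsilon_0\le1$. First let $d=2$. Let $V=|x|^2/2$, and let $\mu_0$ be the standard Gaussian measure on $\mathbb R^4$.

Let $B^k$ be the unit disc centred at $(4k,0)$. Choose $g_k\in C_c^\infty(B^k)$ with $\|g_k\|_{L^2(\mu_0)}=1$. Then choose $\vartheta_k\in C_c^\infty((0,\infty))$ such that
$$\|(1-\vartheta_k(|v|))\,v\cdot\nabla g_k\|_{L^2(\mu_0)}\le1/k.$$
Put $G_k=-\vartheta_k(|v|)\,v^\perp\cdot\nabla g_k$, so that $\partial_\varphi G_k=\vartheta_k\,v\cdot\nabla g_k$.

Apply Proposition 9 to $G_k$ on $B^k$, with $N=N_k$ large enough and with tolerance $\varepsilon_k\le\varepsilon_0/3$. Call the resulting functions $W_k$ and $u_k$. The sum $W=\sum W_k$ is locally finite, with disjoint supports. So $W$ is smooth and $\|W\|_{C^{4/7}}\le\varepsilon_0$.

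Let $\Phi=V+W$. Then $e^{-2}\le d\mu/d\mu_0\le e^2$. For $f_k=g_k+u_k$ we have
$$\nabla_vf_k=\nabla_vu_k,\qquad Tf_k=(1-\vartheta_k)\,v\cdot\nabla g_k+\big(T_{V+W_k}u_k+\partial_\varphi G_k\big).$$
For functions supported in $B^k\times\{|v|<N_k\}$, the norms of $\mathcal V$ and $\mathcal V'$ are bounded by multiples of $\|\cdot\|_1$ and $\|\cdot\|_{-1}$. The multiples depend only on $k$ and $N_k$. We can therefore choose $\varepsilon_k$ so small that $\|u_k\|_{\mathcal V}\to0$ and $\|Tf_k\|_{\mathcal V'}\to0$.

After normalization, the $f_k$ form an orthonormal sequence in $L^2(\mu)$, belong to $\mathcal K$, and satisfy
$$\|\nabla_vf_k\|_{L^2(\mu)}+\|Tf_k\|_{\mathcal V'}\to0.\tag{23}$$
For $d>2$, use the same $W$ and $f_k$ as functions of the first two position and velocity coordinates. Since $\mu$ is then a product measure, (23) still holds.

For any admissible $\Sigma$, (23) gives $\|Lf_k\|_{\mathcal V'}\to0$. By (3),
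$$(1-L)^{-1}f_k-f_k=(1-L)^{-1}Lf_k\to0\quad\text{in }L^2(\mu).$$
Hence the resolvent is not compact. Moreover $\mu(f_k)\to0$ by orthonormality, so
$$1=\lim_k\|(1-L)^{-1}f_k-\mu(f_k)\|_{L^2(\mu)}\le\int_0^\infty e^{-t}\|e^{tL}-\mu\|\,dt.$$
The function $t\mapsto\|e^{tL}-\mu\|$ is nonincreasing and at most $1$. It must therefore equal $1$ for all $t$. ∎
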